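\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\del}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\define}[1]{\textbf{#1}}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{NP-hardness of fibering via doubling and de-spinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is NP-hard to decide whether a closed hyperbolic 3-manifold fibers over the circle. Together with a recent theorem of Baroni, this makes the fibering problem NP-complete. It is also NP-hard to decide whether a hyperbolic link in the 3-sphere has a fibered orientation, and \#P-hard to count such orientations. The examples come from the doubling and de-spinning construction that Landry, Minsky and Taylor used to study endperiodic maps. We leave in place a cohomological obstruction that they remove, and use it to impose prescribed sign conditions on the fibered classes.
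\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a compact, connected, orientable 3-manifold, presented by a triangulation. The \define{fibering problem} asks whether $M$ is a surface bundle over the circle. A classical relative asks whether a link in $S^3$, presented by a diagram, has a \define{fibered orientation}, meaning one that makes it the oriented binding of an open book.

Thurston reduced the fibering problem to finitely many cases: the classes dual to fibers are the integral points in the open cones over certain faces of his norm ball \cite{Thu86}. Normal surface theory makes this effective \cite{TW96,CT09}, and Baroni has recently proved that the problem lies in NP \cite{Bar26}. To our knowledge no lower bound was known. In particular, it was open whether fibering, like unknottedness \cite{HLP99,Lac21}, might have short certificates in the negative case too.

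In this paper we prove that fibering is NP-hard, even for hyperbolic manifolds. The proof builds a manifold whose fibered classes are governed by a given system of inequalities (Theorem~\ref{th:intro_signs}). From it we obtain the following.

\begin{itemize}
\item The fibering problem is NP-complete. Unless $\mathrm{NP}=\mathrm{coNP}$, failure to fiber has no certificate that can be checked in polynomial time. See Theorem~\ref{th:intro_closed}.
\item For hyperbolic links, it is NP-hard to decide whether the exterior fibers, NP-hard to decide whether there is a fibered orientation, and \#P-hard to count fibered orientations. See Theorem~\ref{th:intro_links}.
\item By Stallings' theorem, it is NP-hard to decide whether a word-hyperbolic group, given by a presentation, maps onto $\ZZ$ with finitely generated kernel.
\end{itemize}

\subsection{Motivation from depth one foliations}

The noncompact leaves of a depth one foliation of a sutured manifold $N$ spiral onto its boundary, in a way recorded by a \emph{juncture class} in $H^1(\del N)$. Landry, Minsky and Taylor \cite[\S3]{LMT23} glue $N$ to a copy of itself with the opposite coorientation. They then truncate the spirals on the two sides so that they join up into the fiber of a fibration, a process they call \emph{de-spinning}. In this way they exhibit the foliation cones of Cantwell--Conlon \cite{CC99} as pullbacks of fibered cones of a closed manifold \cite[\S7]{LMT23}.

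Two features of their construction matter here. First, de-spinning only requires cohomology classes to match along the seam. The gluing map can otherwise be as complicated as one likes, and this freedom is what makes the result hyperbolic. Second, reversing the coorientation negates the juncture class, so the untwisted double need not de-spin. They remove this obstruction with a gluing map that acts on homology by $-1$.

\subsubsection*{Keeping the obstruction}
We use the first feature to stack many sutured manifolds in a cycle, and the second as the source of hardness. Our basic piece is the exterior $W$ of a two-strand string link. A class $(p,q)\in H^1(W)\cong\ZZ^2$ behaves like the class of a depth one foliation in three of the four open quadrants. In the untwisted double of $W$, a class and its negative must both be of this kind, which leaves the condition
\[
pq<0.
\]
This condition is not convex, and a conjunction of such conditions can express a Boolean formula.

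For links we must bound how far the spirals are followed before they are truncated. We therefore carry out the de-spinning in a Novikov ring, where the bound is easy to track. The foliations explain the construction, but the proofs do not rely on them.

\subsubsection*{Motivation from algorithmic topology}
Known NP-hard problems in dimension three include bounding the genus of a knot in a 3-manifold \cite{AHT06}, the Thurston complexity of an unoriented link \cite{Lac17}, the Heegaard genus \cite{BDS17} and the unlinking number \cite{MRST21}. Each of these compares an invariant with a numerical threshold. For fibering one needs control of all faces of the norm ball at once. Thurston prescribed the fibered faces when $b_1=2$ \cite{Thu86}, whereas for graph manifolds either every top-dimensional face is fibered or none is \cite{Cig24}. A reduction calls for exponentially many candidate faces in a manifold of polynomial size.

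\subsection{Main results}

We reduce from not-all-equal satisfiability. A \define{formula} $\Phi$ is a list of triples of variables, called clauses. A \define{solution} assigns a sign to each variable so that no clause receives three equal signs. Deciding whether a solution exists is NP-complete \cite{Sch78}, and counting solutions is \#P-complete \cite{CH96}.

\begin{thm}[Closed manifolds]\label{th:intro_closed}
There is a polynomial-time algorithm that turns a formula $\Phi$ into a triangulated closed orientable hyperbolic 3-manifold which fibers over the circle if and only if $\Phi$ has a solution.
\end{thm}

See Section~\ref{sec:closed}. Baroni's theorem \cite{Bar26} is needed only to pass from NP-hardness to NP-completeness.

For links, a single construction handles both meanings of the word ``fibered.''

\begin{thm}[Links]\label{th:intro_links}
There is a polynomial-time algorithm that turns a formula $\Phi$ into a diagram of a hyperbolic link $L\subset S^3$ and a number $e\in\{1,2\}$ such that
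\begin{enumerate}
\item the number of fibered orientations of $L$ is $2^e$ times the number of solutions of $\Phi$, and
\item if $\Phi$ has no solution, then the exterior of $L$ does not fiber over the circle.
\end{enumerate}
\end{thm}

See Section~\ref{sec:links}. The first Betti numbers of these examples grow with $\Phi$. We make no claim about knots, or about testing one given cohomology class.

Both theorems rest on the following construction.

\begin{thm}[Sign conditions]\label{th:intro_signs}
Let $\Sigma$ be a compact, connected, oriented surface and $h$ an orientation-preserving homeomorphism of $\Sigma$ fixing $\del\Sigma$ pointwise. Let $Y_1,\dots,Y_k\subset\Sigma$ be pairs of pants, possibly overlapping, with no null-homotopic cuff. Let $x_j,y_j\in H_1(\Sigma)$ be the classes of two cuffs of $Y_j$, with the boundary orientation. There is a 3-manifold $M\supset\Sigma$ with the following properties.
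\begin{enumerate}
\item Every $h$-invariant $\xi\in H^1(\Sigma;\ZZ)$ with $\xi(x_j)\xi(y_j)<0$ for all $j$ extends to a fibered class of $M$.
\item No fibered class $\omega$ of $M$ has $\omega(x_j)\omega(y_j)>0$ for any $j$.
\item $M$ is hyperbolic, provided that no essential nonperipheral simple closed curve is $h$-periodic and can be isotoped off each $Y_j$.
\end{enumerate}
\end{thm}

See Theorem~\ref{th:fibered} and Theorem~\ref{th:hyperbolic}.

\section{Background}

This section fixes a criterion for fibering and the combinatorial problem that we will encode. All 3-manifolds are compact, connected and orientable.

\subsection{Fibered classes and Novikov rings}

A nonzero class in $H^1(M;\ZZ)$ is \define{fibered} if it is induced by a fibration $M\to S^1$. The fibered classes are the integral points of an open cone in $H^1(M;\RR)$, which may be empty or disconnected \cite{Thu86}. An orientation of a link determines the class that takes the value $1$ on each oriented meridian, and the orientation is fibered exactly when this class is.

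Let $G$ be a group and $\omega\colon G\to\ZZ$ a homomorphism. We call $\omega(g)$ the \define{degree} of $g$. The \define{Novikov ring} $\Lambda=\Lambda(G,\omega)$ consists of the formal integral sums of elements of $G$ that have finitely many terms of degree below any given bound. Let $\Lambda_c$ be the set of sums whose terms all have degree at least $c$. Every element of $\Lambda$ lies in some $\Lambda_c$, and $\Lambda_c\Lambda_{c'}\subset\Lambda_{c+c'}$. Geometric series give two facts.
\begin{itemize}
\item[(N1)] An element whose part of least degree is a single term $\pm g$ is a unit.
\item[(N2)] If $Q$ is a square matrix with entries in $\Lambda_1$, then $1-Q$ is invertible.
\end{itemize}

Let $\mathfrak a\subset\ZZ G$ be the augmentation ideal, put $\DD=\Lambda\otimes_{\ZZ G}\mathfrak a$, and write $dg=1\otimes(g-1)$. Then $d(gg')=dg+g\,dg'$. Hence, for a word $w$ in elements $g_i$, we have $dw=\sum_i(\del w/\del g_i)\,dg_i$, where the coefficients are Fox derivatives. The group $H_1(G;\Lambda)$ is the kernel of the map $\DD\to\Lambda$ sending $dg$ to $g-1$. If $\omega(s)\ne0$, then by (N1) this map carries $\Lambda\,ds$ isomorphically onto $\Lambda$. Thus
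\begin{equation}\label{eq:H1}
H_1(G;\Lambda)\cong\DD/\Lambda\,ds .
\end{equation}

\begin{theorem}[Sikorav, Stallings]\label{th:criterion}
Let $M$ be irreducible, let $G=\pi_1M$, and let $\omega\colon G\to\ZZ$ be nonzero.
\begin{enumerate}
\item If $H_1(G;\Lambda(G,\omega))=H_1(G;\Lambda(G,-\omega))=0$, then $\ker\omega$ is finitely generated.
\item The class $\omega$ is fibered if and only if $\ker\omega$ is finitely generated.
\end{enumerate}
\end{theorem}

Item (1) combines \cite{BNS87} with \cite{Sik87}; see also \cite{Kie20}. Item (2) is \cite{Sta62}.

\subsection{Sign systems}

A \define{sign system} in unknowns $\xi_1,\dots,\xi_n$ is a finite list of inequalities
\begin{equation}\label{eq:sign}
\xi_j\sum_{i\in J}\xi_i<0,\qquad j\notin J,\quad |J|\in\{1,3,5\},
\end{equation}
such that every unknown occurs in at least one inequality with $|J|=1$. We assume that every variable of a formula occurs in some clause.

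\begin{lemma}\label{lem:signs}
From a formula $\Phi$ one can compute in polynomial time a sign system such that
\begin{enumerate}
\item its solutions in $\{\pm1\}^n$ are in bijection with the solutions of $\Phi$, and
\item if it has a real solution, then $\Phi$ has a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Take one unknown for each variable. For each clause $(v_1,v_2,v_3)$ take six new unknowns $z_1,\dots,z_6$, and require the following eight products to be negative:
\begin{gather*}
z_1v_1,\quad z_2v_1,\quad z_3v_2,\quad z_4v_2,\quad z_5v_3,\quad z_6z_5,\\
(z_1+z_2+z_6)\,v_1,\qquad (z_1+z_2+z_3+z_4+z_6)\,z_5 .
\end{gather*}
Over $\{\pm1\}$, the first six conditions determine the $z_i$ from the $v_i$. The last two products then equal $v_1v_3-2$ and $2(v_1+v_2)v_3-1$. The former is always negative, and the latter is negative unless $v_1=v_2=v_3$. This proves (1).

In a real solution every unknown is nonzero. If $v_1,v_2,v_3$ had the same sign, then $z_3$, $z_4$, $z_5$ and $z_1+z_2+z_6$ would all have the opposite sign, and the last product would be positive. So the signs of the variables solve $\Phi$.
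\end{proof}

\section{Stacks of doubles}\label{sec:construction}

We now build the manifold of Theorem~\ref{th:intro_signs}.

\subsection{The clasp}

Let $W$ be the exterior of the trivial two-strand tangle in a ball $B$. It is a genus two handlebody, and $\pi_1W$ is free on meridians $a,b$. Its boundary consists of the four-holed sphere $Z=W\cap\del B$ and two annuli $V_1,V_2$ around the strands.

A \emph{geometric basis} of $\pi_1Z$ is a quadruple of loops, with product $1$, that circle the four holes along a fan of disjoint arcs. One geometric basis maps to $(a,b,b^{-1},a^{-1})$ in $\pi_1W$. Conjugating two adjacent entries by their product, or by its inverse, is realized by a Dehn twist and so gives another geometric basis. Set $[b,a]=bab^{-1}a^{-1}$ and
\begin{gather*}
a'=(ab)a^{-1}(ab)^{-1},\qquad b'=(ab)b^{-1}(ab)^{-1},\\
u(a,b)=[b,a]\,b\,[b,a]^{-1}=bab^{-1}a^{-1}baba^{-1}b^{-1}.
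\end{gather*}
Then $a',b'$ is a free basis, and $bb'=[b,a]=[b',a']$. Twisting the last two entries and then the middle two gives
\[
(a,b,b^{-1},a^{-1})\longmapsto(a,b,b',a')\longmapsto\big(a,\ u(a,b),\ u(a',b'),\ a'\big).
\]

Take the simple closed curve through the base point that encloses the first two arcs of this last fan, and let $V_3\subset Z$ be an annular neighborhood of it. The rest of $Z$ consists of two pairs of pants $R_-$ and $R_+$. The images of their fundamental groups in $\pi_1W$ are
\begin{equation}\label{eq:pants}
\langle a,\,u(a,b)\rangle\qquad\text{and}\qquad\langle a',\,u(a',b')\rangle,
\end{equation}
respectively. Each component of $V=V_1\cup V_2\cup V_3$ joins $R_-$ to $R_+$. We call $W$, with this decomposition of its boundary, the \define{clasp}.

Let $x,y\in H_1(W)$ be the classes of $a,b$. For a suitable orientation of $R_-$, its cuffs represent $x$, $y$ and $-x-y$. Writing $u=u(a,b)$, we have
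\begin{equation}\label{eq:fox}
\frac{\del u}{\del b}=1-bab^{-1}+[b,a]+[b,a]ba-u .
\end{equation}
The five terms have homology classes $0,x,0,x+y,y$. So the abelianization of \eqref{eq:fox} is
\[
\tau(t_1,t_2)=2-t_1-t_2+t_1t_2 .
\]

\begin{lemma}\label{lem:clasp}
The inclusions $R_\pm\to W$ are isomorphisms on homology. On fundamental groups they are injective but not surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:pants} it is enough to treat $R_-$. The first claim holds because $u$ is homologous to $b$. The subgroup $\langle a,u\rangle$ is therefore noncyclic, hence free of rank two. Since free groups of finite rank are Hopfian, $\pi_1R_-$ injects. If $b$ were a word in $a$ and $u$, the chain rule would make $\tau$ a unit of $\ZZ[t_1^{\pm1},t_2^{\pm1}]$, which it is not.
\end{proof}

\subsection{Blocks and their doubles}

Let $\Sigma$ be a compact, connected, oriented surface. Let $Y$ be a pair of pants in its interior with no null-homotopic cuff. Number the cuffs, and let $x_Y,y_Y$ be the classes of the first two. Identify $\del W$ with $\del(Y\times I)$ so that $R_-=Y\times0$, $R_+=Y\times1$, the annulus $V_i$ lies over the $i$th cuff, and $x,y$ correspond to $x_Y,y_Y$. Writing $\Sigma'$ for the closure of $\Sigma\smallsetminus Y$, define the \define{block}
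\[
N_Y=(\Sigma'\times I)\cup_VW .
\]
Its two ends $\del_\pm N_Y$ are copies of $\Sigma$. Let $\ol N_Y$ be a second copy with the ends exchanged, also called a block. The \define{double} $N_Y\cup\ol N_Y$ is glued along $\del_+N_Y$ by the identity. It contains the \define{doubled clasp}
\[
P=W\cup_{R_+}\ol W .
\]

\begin{definition}\label{def:M}
Let $Y_1,\dots,Y_k$ be pairs of pants as above, with $k\ge1$, and let $h$ be an orientation-preserving homeomorphism of $\Sigma$ fixing $\del\Sigma$ pointwise. The manifold $M=M(Y_1,\dots,Y_k;h)$ is obtained by gluing
\[
N_{Y_1},\ \ol N_{Y_1},\ \dots,\ N_{Y_k},\ \ol N_{Y_k}
\]
end to end in a cycle. The gluing that closes the cycle is $h$, and the others are the identity.
\end{definition}

The copies of $\Sigma$ between blocks are the \define{levels} of $M$. We identify $\Sigma$ with the level $\del_-N_{Y_1}$ and abbreviate $x_{Y_j},y_{Y_j}$ to $x_j,y_j$.

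\begin{lemma}\label{lem:M}
Let $M$ be as in Definition~\ref{def:M}.
\begin{enumerate}
\item For either sign, $\pi_1N_Y$ is the amalgam of $\pi_1(\del_\pm N_Y)$ and $\pi_1W$ over $\pi_1R_\pm$. The blocks and $M$ are irreducible, and the levels are incompressible.
\item There is an exact sequence
\[
0\to\ZZ\to H^1(M;\ZZ)\to H^1(\Sigma;\ZZ)^h\to0,
\]
where $\ZZ$ is generated by the class dual to $\Sigma$. The classes $x,y$ of the clasp in $N_{Y_j}$ or $\ol N_{Y_j}$ are homologous in $M$ to $x_j,y_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The block deformation retracts onto $\del_\pm N_Y\cup W$, which gives the amalgam. Its ends are $\pi_1$-injective by Lemma~\ref{lem:clasp}. It is irreducible because it is a union of handlebodies along the incompressible annuli $V$. The statements about $M$ in (1) follow.

By Lemma~\ref{lem:clasp} and excision, each end of a block includes as a homology isomorphism, and so the same is true for a double. Folding the double onto $N_Y$ shows that its two ends induce the same map on $H_1(\Sigma)$. Now (2) follows from the Mayer--Vietoris sequence.
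\end{proof}

\section{Fibered classes and de-spinning}\label{sec:fibered}

In this section we prove the first two items of Theorem~\ref{th:intro_signs}.

\begin{theorem}\label{th:fibered}
Let $M=M(Y_1,\dots,Y_k;h)$.
\begin{enumerate}
\item If $\xi\in H^1(\Sigma;\ZZ)$ is $h$-invariant and $\xi(x_j)\xi(y_j)<0$ for all $j$, then all but finitely many of its integral extensions to $M$ are fibered.
\item A class $\omega$ with $\omega(x_j)\omega(y_j)>0$ for some $j$ is not fibered.
\end{enumerate}
\end{theorem}

\subsubsection*{Summary of the section}
Section~\ref{sec:spinnable} introduces an algebraic substitute for a depth one foliation and checks it on blocks. Section~\ref{sec:despin} de-spins it, proving (1). Section~\ref{sec:obstruction} uses the reflection of the double to prove (2).

\subsection{Spinnable classes}\label{sec:spinnable}

Let $\pi$ be a group with a homomorphism $\xi\colon\pi\to\ZZ$, and let $S,S'\subset\pi$ be finite. We say that $S$ \define{controls} $S'$ \define{with loss} $C\ge0$ if, in the module $\DD$ of $(\pi,\xi)$, each $dg'$ with $g'\in S'$ is a linear combination of the $dg$ with $g\in S$, with coefficients in $\Lambda_{-C}$. If $C$ is not mentioned, any finite loss is allowed. Three properties are immediate:
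\begin{itemize}
\item control is transitive, and losses add;
\item control persists, with the same loss, under any degree-preserving homomorphism of groups;
\item $S$ controls every finite subset of the subgroup it generates.
\end{itemize}

By a \define{cobordism} we mean a 3-manifold $N$ with disjoint connected surfaces $\del_\pm N\subset\del N$, an arc joining their base points, and finite generating sets $S_\pm$ of their fundamental groups. We use the arc to regard both $S_-$ and $S_+$ as subsets of $\pi_1N$.

\begin{definition}
A class $\xi\in H^1(N;\ZZ)$ is \define{spinnable} if, with respect to both $\xi$ and $-\xi$, each of $S_-$ and $S_+$ controls every finite subset of $\pi_1N$. It has \define{loss at most $C$} if, with respect to both $\xi$ and $-\xi$, these two sets control each other with loss $C$.
\end{definition}

Every spinnable class has finite loss. The loss depends on the arc and the generating sets, but spinnability does not. Every class on a product $\Sigma\times I$ is spinnable.

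\begin{lemma}[Stacking]\label{lem:stack}
Let $N$ be obtained by gluing cobordisms $N_1,\dots,N_m$ end to end, matching base points and generating sets. If $\xi|_{N_i}$ is spinnable with loss at most $C_i$ for each $i$, then $\xi$ is spinnable with loss at most $\sum C_i$.
\end{lemma}

\begin{proof}
By transitivity, the generating set at either end of $N$ controls the generating set of each intermediate surface. It therefore controls a finite generating set of each $\pi_1N_i$, and these together generate $\pi_1N$. The losses add along the way.
\end{proof}

The next argument is the mechanism of Brown's algorithm for one-relator groups \cite{Bro87}.

\begin{lemma}\label{lem:block}
A class $\xi$ on a block with $\xi(x)\xi(y)<0$ is spinnable.
\end{lemma}

\begin{proof}
The definition is symmetric in the two ends, so we may take the block to be $N_Y$. Put $p=\xi(x)$ and $q=\xi(y)$. By Lemma~\ref{lem:M}(1), after a choice of base path, $a$ and $u$ lie in $\langle S_-\rangle$, and $\pi_1N_Y$ is generated by $S_-$ and $b$. In $\DD$ we have
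\[
du=\frac{\del u}{\del a}\,da+\frac{\del u}{\del b}\,db .
\]
The five terms of \eqref{eq:fox} have degrees $0,p,0,p+q,q$. Since $pq<0$, the least of these is $\min(p,q)$, and it occurs exactly once. By (N1), $\del u/\del b$ is a unit, so $\{a,u\}$ controls $\{b\}$. Hence $S_-$ controls a generating set, and with it every finite subset.

For $S_+$ we repeat the argument with the basis $a',b'$, whose degrees are $-p,-q$. Finally, the hypothesis is unchanged when $\xi$ is replaced by $-\xi$.
\end{proof}

\subsection{De-spinning}\label{sec:despin}

The following is our counterpart of the de-spinning of \cite[\S3.2]{LMT23}. The loss plays the role of the number of turns of the spirals that must be kept.

\begin{proposition}[De-spinning]\label{prop:despin}
Let $M$ be irreducible and obtained from a cobordism $N$ by gluing $\del_+N$ to $\del_-N$, so that $S_+$ is matched with $S_-$ and the arc closes up to a loop $s$. Let $\omega\in H^1(M;\ZZ)$. If $\omega|_N$ is spinnable with loss at most $C$ and $|\omega(s)|>C$, then $\omega$ is fibered.
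\end{proposition}

\begin{proof}
The group $G=\pi_1M$ is generated by $\pi_1N$ and $s$, and in $G$ we have $S_+=sS_-s^{-1}$. We work in the quotient $\DD/\Lambda\,ds$ for $(G,\omega)$, where $d(sgs^{-1})=s\,dg$. Let $v$ be the column vector $(dg)_{g\in S_-}$. The corresponding vector for $S_+$ is $sv$. Since the two sets control each other, there are matrices $Q_1,Q_2$ with entries in $\Lambda_{-C}$ such that
\[
v=Q_1s\,v\qquad\text{and}\qquad v=s^{-1}Q_2\,v .
\]
If $\omega(s)>C$, then the entries of $Q_1s$ lie in $\Lambda_1$. If $\omega(s)<-C$, then those of $s^{-1}Q_2$ do. In either case (N2) gives $v=0$.

As $S_-$ controls a generating set of $\pi_1N$, it follows that $d$ vanishes on $\pi_1N$, and hence on $G$. By \eqref{eq:H1}, $H_1(G;\Lambda(G,\omega))=0$. The hypotheses also hold for $-\omega$, so Theorem~\ref{th:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fibered}(1)]
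Cut $M$ along $\Sigma$. The result $N$ is a stack of blocks followed by the mapping cylinder of $h$. By Lemma~\ref{lem:M}(2), all integral extensions $\omega$ of $\xi$ have the same restriction to $N$, and $\omega(s)$ takes each integer value for exactly one of them. This restriction is spinnable by Lemmas~\ref{lem:block} and~\ref{lem:stack}. Now apply Proposition~\ref{prop:despin}.
\end{proof}

\subsection{The obstruction}\label{sec:obstruction}

Item (2) of Theorem~\ref{th:fibered} is a case of the next proposition, which does not depend on how the doubled clasp sits in the ambient manifold. The proof localizes the classical fact that the Alexander polynomial of a fibration is monic. It uses the description of the roots of that polynomial by twisted cocycles, due to Burde and de Rham \cite{Bur67,dR67}.

\begin{proposition}\label{prop:obstruction}
Let $X$ be a 3-manifold containing $P$ in its interior. If $\omega\in H^1(X;\ZZ)$ satisfies $\omega(x)\omega(y)>0$, then $\omega$ is not fibered.
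\end{proposition}

\begin{proof}
Replacing $\omega$ by $-\omega$ if necessary, we may assume that $p=\omega(x)$ and $q=\omega(y)$ are positive. The polynomial
\[
\tau(z^p,z^q)=z^{p+q}-z^p-z^q+2
\]
is monic with constant term $2$. So it has a root $\zeta\ne0$ that is not an algebraic unit. Let $\CC_\zeta$ be the local system in which $g$ acts by $\zeta^{\omega(g)}$.

Define a cocycle $\delta\colon\pi_1W\to\CC_\zeta$ by $\delta(a)=0$ and $\delta(b)=1$. It is not a coboundary, because $\zeta^p\ne1$ and so the only coboundary vanishing on $a$ is zero. By \eqref{eq:fox}, $\delta(u)=\tau(\zeta^p,\zeta^q)=0$. Thus $[\delta]\in H^1(W;\CC_\zeta)$ is nonzero and restricts to zero on $R_-\cup V\simeq R_-$.

Let $r\colon P\to W$ be the folding retraction. It is an isomorphism on homology by Lemma~\ref{lem:clasp}, so the local system on $P$ is pulled back by $r$. Since $r(\del P)=R_-\cup V$, the class $r^*[\delta]$ vanishes on $\del P$. By Mayer--Vietoris it extends to a class on $X$. This extension restricts to $[\delta]$ on $W$, so $H^1(X;\CC_\zeta)\ne0$.

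Suppose $\omega$ is induced by a fibration with fiber $F$. By the Wang sequence, $\zeta$ or $\zeta^{-1}$ is an eigenvalue of the monodromy on $H^0(F;\CC)$ or $H^1(F;\CC)$. The monodromy acts by an automorphism of the integral lattice, so its eigenvalues are algebraic units. This contradicts the choice of $\zeta$.
\end{proof}

\section{Hyperbolicity}\label{sec:hyperbolic}

We turn to the last item of Theorem~\ref{th:intro_signs}. As in \cite[\S3.3]{LMT23}, the point is that the essential annuli of the pieces do not close up into tori.

\begin{theorem}\label{th:hyperbolic}
Suppose that no essential nonperipheral simple closed curve in $\Sigma$ is $h$-periodic up to isotopy and can be isotoped off each $Y_j$. Then the interior of $M(Y_1,\dots,Y_k;h)$ has a complete hyperbolic metric of finite volume.
\end{theorem}

\subsection{Annuli and disks in the clasp}

A \emph{product disk} in $W$ is a properly embedded disk meeting each of $R_\pm$ in one arc and meeting $V$ in two spanning arcs.

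\begin{lemma}\label{lem:simple}
The clasp has the following properties.
\begin{enumerate}
\item Let $A\subset W$ be a properly embedded incompressible annulus, each of whose boundary curves lies in $R_-$, $R_+$ or $V$. Then both curves are isotopic in $\del W$ to the core of the same $V_i$, and $A$ is parallel to the annulus they cobound.
\item Every product disk is parallel to a disk in $\del W$ made of a rectangle in $V$ and one half-disk in each of $R_\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each boundary curve is isotopic to the core of some $V_i$. The three cores represent $x$, $y$ and $x+y$ up to sign, so the same core occurs twice. Let $A'\subset\del W$ be the annulus between the two curves. The torus $A\cup A'$ bounds a submanifold $U\subset W$. Since $A$ is incompressible, $U$ is irreducible with free fundamental group, and so it is a solid torus. The core of $A'$ is primitive in $H_1(W)$, so it generates $\pi_1U$. Hence $A$ is parallel to $A'$.

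(2) Let $D$ be a product disk, and suppose that the arc $D\cap R_-$ is essential in $R_-$. Cut $W$ along $D$ to obtain $W^*$. This cuts $R_-$ into a union $R^*$ of one or two annuli. The pair $(D,D\cap R_-)$ has trivial homology, so
\[
H_*(W^*,R^*)\cong H_*(W,R_-)=0 .
\]
The components of $W^*$ are handlebodies. Each is therefore a solid torus containing one annulus of $R^*$, whose core generates its fundamental group. By van Kampen's theorem $\pi_1R_-\to\pi_1W$ is onto, contrary to Lemma~\ref{lem:clasp}.

So $D\cap R_-$ cuts off a half-disk of $R_-$, and likewise for $R_+$. The two spanning arcs then lie in one $V_i$ and divide it into two rectangles. The half-disks abut the same rectangle, since otherwise $\del D$ would be homotopic to the core of $V_i$. The claim follows because $W$ is irreducible.
\end{proof}

\subsection{Annuli and tori in a block}

\begin{lemma}\label{lem:annuli}
A block $N=N_Y$ contains no incompressible torus. Every properly embedded incompressible annulus with boundary in $\del_-N\cup\del_+N$ is either parallel into $\del_\pm N$ or isotopic to $c\times I$ for a curve $c\subset\Sigma'$.
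\end{lemma}

\begin{proof}
Let $A$ be an incompressible torus, or an annulus as in the statement that is not parallel into $\del_\pm N$. Isotope $A$, keeping its boundary in $\del_\pm N$, so that it is transverse to $V$ and $A\cap V$ has as few components as possible. Both surfaces are incompressible and $N$ is irreducible, so every circle of $A\cap V$ is essential in both.

Suppose an arc of $A\cap V$ has both endpoints on the same end of $N$, say $\del_+N$. An outermost such arc cuts off a disk $D\subset V$ whose interior misses $A$. If the arc is essential in $A$, then $D$ is a boundary compression. As $\del_+N$ is incompressible and $N$ is irreducible, $A$ is then parallel into $\del_+N$, which we excluded. Otherwise the arc cuts off a disk $D'\subset A$. Then $D\cup D'$ is parallel into $\del_+N$, and pushing $D'$ across the ball of parallelism reduces $A\cap V$. So every arc of $A\cap V$ joins the two ends of $N$.

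If there is such an arc, then $V$ cuts $A$ into rectangles, and those lying in $W$ are product disks. By Lemma~\ref{lem:simple}(2), an innermost one can be pushed across $V$, again reducing $A\cap V$. Hence there are no arcs.

If $A\cap V$ contains circles, then the components of $A\cap W$ are annuli as in Lemma~\ref{lem:simple}(1), each with a boundary curve in $V$. An innermost one can be pushed out of $W$, which reduces $A\cap V$ once more.

Thus $A$ lies in $W$ or in $\Sigma'\times I$. The components of these have free fundamental groups, so $A$ is an annulus. If $A\subset W$, then it is isotopic to some $V_i$ by Lemma~\ref{lem:simple}(1). If $A\subset\Sigma'\times I$, then it is vertical by the classification of incompressible surfaces in a product \cite[\S3]{Wal68}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hyperbolic}]
By Lemma~\ref{lem:M}, $M$ is Haken, and its boundary is a union of tori. It is not Seifert fibered. Otherwise the incompressible nonseparating surface $\Sigma$, which has negative Euler characteristic, would be horizontal, and cutting along it would give a product. But $\pi_1\Sigma$ is already a proper subgroup of $\pi_1N_{Y_1}$. By Thurston's hyperbolization theorem (see \cite{Kap01}), it remains to show that every incompressible torus $T\subset M$ is boundary parallel.

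Isotope $T$ to meet the levels transversely in as few curves as possible. By Lemma~\ref{lem:annuli} it does meet them. They cut it into incompressible annuli, none parallel into a level. Again by Lemma~\ref{lem:annuli}, each of these annuli crosses its block, and its two boundary curves represent the same isotopy class in $\Sigma$, one that can be realized off the corresponding $Y_j$.

Start at a curve $c$ of $T\cap\Sigma$ and follow $T$ around the cycle of blocks. We find that $c$ can be isotoped off each $Y_j$, and that $T$ next returns to $\Sigma$ along a curve isotopic to $h(c)$. Since $T$ closes up, $c$ is $h$-periodic. By hypothesis, $c$ is peripheral.

Each annulus of $T$ therefore cuts off a collar of a component of $\del\Sigma\times I$ in its block. The innermost of these collars fit together into a collar of a boundary torus of $M$. Its frontier lies in $T$, and hence equals $T$.
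\end{proof}

\section{Hardness for closed manifolds and links}

We now prove Theorems~\ref{th:intro_closed} and~\ref{th:intro_links}. Fix a formula $\Phi$, and let $n$ be the number of unknowns in the sign system of Lemma~\ref{lem:signs}. The algorithms below use finitely many auxiliary objects that do not depend on $\Phi$, so it is enough to know that these exist.

\subsection{From inequalities to pairs of pants}\label{sec:pants}

Let $F_n$ be a disk with $n$ holes in a row, bounded by coherently oriented curves $c_1,\dots,c_n$. We write $\xi_i=\xi(c_i)$ for $\xi\in H^1(F_n)$. For $r\in\{1,3,5\}$, let $Y^r\subset F_n$ be the round pair of pants whose first cuff surrounds the first $r$ holes and whose second cuff surrounds the next hole.

Given an inequality \eqref{eq:sign}, put $r=|J|$. Choose a braid $\beta$, of length at most $6n$ in the Artin generators $\sigma_i^{\pm1}$, that moves the holes in $J$ to the first $r$ positions and the hole $j$ to the next. The pair of pants $Y=\beta^{-1}(Y^r)$ satisfies
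\[
\xi(x_Y)\,\xi(y_Y)=\xi_j\sum_{i\in J}\xi_i .
\]
The double of $N_Y$ is the double of $N_{Y^r}$ placed between the mapping cylinders of $\beta$ and $\beta^{-1}$.

Let $Y_1,\dots,Y_k$ be the pairs of pants obtained from all the inequalities. Every unknown occurs in an inequality with $|J|=1$, so every $c_i$ is isotopic to a cuff of some $Y_j$.

\subsection{Closed manifolds}\label{sec:closed}

Let $\Sigma\supset F_n$ be the double of $F_n$ along its boundary, a closed surface of genus $n$. Let $c_0$ be the outer boundary of $F_n$. For $1\le i\le n$, let $e_i$ be the double of the straight arc from $c_{i-1}$ to $c_i$. The curves $e_1,c_1,\dots,e_n,c_n$ form a chain that fills $\Sigma$. Let $h$ be the product of the right Dehn twists about the disjoint curves $e_1,\dots,e_n$, and set
\[
M_\Phi=M(Y_1,\dots,Y_k;h).
\]

\begin{proof}[Proof of Theorem~\ref{th:intro_closed}]
\emph{Hyperbolicity.} Let $c$ be an $h$-periodic curve that can be isotoped off each $Y_j$. Then $i(c,c_i)=0$ for $1\le i\le n$. By \cite[Proposition 3.4]{FM12},
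\[
i(h^m(c),c)=m\sum_i i(c,e_i)^2\qquad(m\ge1),
\]
so periodicity gives $i(c,e_i)=0$ as well. Since the chain fills, $c$ is inessential. Thus $M_\Phi$ is hyperbolic by Theorem~\ref{th:hyperbolic}.

\emph{Fibering.} A class pulled back by the folding map $\Sigma\to F_n$ vanishes on each $e_i$, and so it is $h$-invariant. Such classes take arbitrary values on $c_1,\dots,c_n$. If $\Phi$ has a solution, then $M_\Phi$ fibers by Lemma~\ref{lem:signs}(1) and Theorem~\ref{th:fibered}(1).

Conversely, suppose that $M_\Phi$ fibers. By the previous paragraph and Lemma~\ref{lem:M}(2), the $c_i$ are linearly independent in $H_1(M_\Phi;\RR)$. Hence all $x_j,y_j$ are nonzero there. The fibered classes are the integral points of a nonempty open cone, so some fibered class $\omega$ is nonzero on every $x_j$ and $y_j$. By Theorem~\ref{th:fibered}(2), the numbers $\omega(c_i)$ solve the sign system. So $\Phi$ has a solution by Lemma~\ref{lem:signs}(2).

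\emph{Size.} Divide $F_n$ into a row of $n$ squares with one hole each. Their doubles divide $\Sigma$ into a row of $n$ pieces. Triangulate all but the two end pieces in the same way, and use the standard subdivision of prisms for products with $I$. Each $\sigma_i$ doubles to a homeomorphism of $\Sigma$ supported in two adjacent pieces.

By Section~\ref{sec:pants}, $M_\Phi$ is a cycle of $O(nk)$ layers. Each layer is a block $N_{Y^r}$ or $\ol N_{Y^r}$, or the mapping cylinder of a doubled $\sigma_i^{\pm1}$ or of a twist about some $e_i$. Each layer is a product outside at most six adjacent pieces. Over those pieces it is one of finitely many manifolds with triangulated boundary, and we fix in advance an extension of each such triangulation to the interior. Assembling these gives a triangulation of $M_\Phi$ with $O(n^2k)$ tetrahedra, in polynomial time.
\end{proof}

\subsection{Links}\label{sec:links}

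Choose $e\in\{1,2\}$ so that $n+e$ is odd. Let $\Sigma=F_{n+e}$, with the new holes placed last and not involved in any $Y_j$ or $\beta$. Put
\[
h=\prod_{i\text{ odd}}\sigma_i^{2}\prod_{i\text{ even}}\sigma_i^{-2}.
\]
This pure braid is pseudo-Anosov by Penner's construction \cite{Pen88}. So $M=M(Y_1,\dots,Y_k;h)$ is hyperbolic by Theorem~\ref{th:hyperbolic}.

Filling $V_1$ and $V_2$ with 2-handles turns $W$ back into the ball $B$. It follows that $N_{Y^r}$ is the exterior of a string link in $D^2\times I$. This consists of a fixed string link $\Theta_r$ on $r+1$ strands, placed beside trivial strands. Hence $M$ is the exterior, in the solid torus $D^2\times S^1$, of the closure of a pure string link $\Theta$. This $\Theta$ is a product of $K=O(nk)$ \define{elementary factors}, each of which is a crossing $\sigma_i^{\pm1}$, some $\Theta_r$, or the reflection of some $\Theta_r$, beside trivial strands. We count the letters of $h$ among these factors.

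Let $s=\{*\}\times S^1$ and $\lambda=\del D^2\times\{*\}$ be the standard curves on the outer boundary torus of $M$. The next lemma is the reason for keeping track of losses.

\begin{lemma}\label{lem:loss}
There is an absolute constant $C_0\ge0$ with the following property. If $\omega\in H^1(M;\ZZ)$ takes the values $\pm1$ on the meridians of the strands, these values solve the sign system, and $|\omega(s)|>C_0K$, then $\omega$ is fibered.
\end{lemma}

\begin{proof}
Make the exterior of each elementary factor into a cobordism, using the vertical arc in $\del D^2\times I$ and the standard meridians at both ends. The restriction of $\omega$ is spinnable, either because the exterior is a product or by Lemma~\ref{lem:block}.

The meridian of a trivial strand is the same group element at both ends, so it contributes no loss. With the trivial strands deleted, only finitely many string links occur, each with finitely many classes taking the values $\pm1$ on meridians. Let $C_0$ be an integer bounding the losses of the spinnable classes among these. Then $\omega$ has loss at most $C_0$ on each factor, since control persists under homomorphisms. Now apply Lemma~\ref{lem:stack} and Proposition~\ref{prop:despin}.
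\end{proof}

Let $m=C_0K+9$, and let $L\subset S^3$ be the closure of $\Theta$ followed by $m$ full twists on all strands. This link has $n+e$ components, and a diagram for it with $O(K+mn^2)$ crossings can be written down in polynomial time. Its exterior $E$ is the Dehn filling of $M$ along the slope $s\lambda^{\pm m}$, the sign depending on conventions.

\begin{proof}[Proof of Theorem~\ref{th:intro_links}]
\emph{Hyperbolicity.} Filling $M$ along $s$ gives the exterior of the closure of $\Theta$. The last strand of $\Theta$ takes part only in a single $\sigma_{n+e-1}^{\pm2}$, so it closes up to a meridian of the neighboring component. This filling is therefore not hyperbolic.

By Thurston's theorem, a filling of $M$ on this one torus is hyperbolic unless it contains an essential sphere, disk, annulus or torus. Two slopes on a boundary torus of a hyperbolic manifold whose fillings both contain such surfaces have intersection number at most $8$; see \cite{Gor99}. The slopes $s$ and $s\lambda^{\pm m}$ have intersection number $m>8$, so $L$ is hyperbolic.

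\emph{Fibered orientations.} Orientations of $L$ correspond to classes $\omega\in H^1(E;\ZZ)$ whose values $\xi_1,\dots,\xi_{n+e}$ on the meridians are $\pm1$.

Suppose that $\omega$ is fibered. Every sum in \eqref{eq:sign} has an odd number of terms, so it is nonzero. The manifold $E$ contains all the doubled clasps of $M$. By Proposition~\ref{prop:obstruction}, $\xi_1,\dots,\xi_n$ solve the sign system.

Suppose conversely that they solve it, and pull $\omega$ back to $M$. Since $n+e$ is odd, $\omega(\lambda)=\pm\sum_i\xi_i$ is nonzero. Since $\omega$ vanishes on the filling slope,
\[
|\omega(s)|=m\,|\omega(\lambda)|\ge m>C_0K .
\]
By Lemma~\ref{lem:loss}, $\omega$ is fibered on $M$, so its kernel in $\pi_1M$ is finitely generated. This kernel surjects onto the kernel of $\omega$ in $\pi_1E$. By Theorem~\ref{th:criterion}(2), $\omega$ is fibered on $E$.

The last $e$ signs are unconstrained, so item (1) follows from Lemma~\ref{lem:signs}(1).

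\emph{Other fibrations.} Suppose that $E$ fibers. The meridians form a basis of $H_1(E)$, so all $x_j,y_j$ are nonzero in $H_1(E;\RR)$. As in the closed case, some fibered class is nonzero on all of them. By Proposition~\ref{prop:obstruction}, its values on the meridians solve the sign system. Lemma~\ref{lem:signs}(2) now gives item (2).
\end{proof}

\end{document}
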